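\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmain}{Theorem}
\renewcommand{\thethmain}{\Alph{thmain}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Ergodicity and exceptional minimal sets\\ for smooth group actions on the circle}
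\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group of $C^2$ circle diffeomorphisms with a dense orbit is ergodic with respect to the Lebesgue measure. In particular every minimal action is ergodic, as conjectured by Ghys and Sullivan. We also prove that an exceptional minimal set of such a group has zero Lebesgue measure and that its complement consists of finitely many orbits of intervals, as conjectured by Ghys, Hector and Sullivan. Nothing is assumed about non-expandable points or about the algebraic structure of the group. The results hold for diffeomorphisms with Lipschitz derivative, and for codimension-one foliations of closed manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Minimality and ergodicity}

An action by circle diffeomorphisms can be indecomposable in a topological or in a measurable sense. The Lebesgue measure is usually not preserved, but its null sets are, and this is enough to define the second notion.

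\begin{definition}
An action on the circle is \emph{minimal} if all of its orbits are dense. It is \emph{ergodic} if every invariant measurable set is Lebesgue-null or has a Lebesgue-null complement.
\end{definition}

An ergodic action need not be minimal. The converse implication is the subject of a long-standing conjecture; see \cite[Conjecture 1.1]{A+} and \cite[Question 17]{Na18}.

\begin{conjecture}[Ghys, Sullivan]\label{conj:erg}
If a finitely generated group of $C^2$ circle diffeomorphisms acts minimally, then its action is ergodic.
\end{conjecture}

The usual approach magnifies small neighborhoods of a density point while keeping the distortion bounded. It is obstructed by the \emph{non-expandable} points, those at which no element of the group has derivative larger than~$1$. Deroin, Kleptsyn and Navas \cite{DKN09} overcame this obstruction under a hypothesis called \emph{property~$(\star)$}: on each side, every non-expandable point is an isolated fixed point of some element.

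\begin{theorem}[{\cite[Theorem A]{DKN09}}]
Conjecture~\ref{conj:erg} holds for groups with property~$(\star)$.
\end{theorem}

Property~$(\star)$ has since been verified for several classes of groups (see Section~\ref{ss:earlier}), but the conjecture has remained open, even for real-analytic actions. Our main result removes the hypothesis. We say that a diffeomorphism is of class $C^{1+\Lip}$ if its derivative is Lipschitz. Diffeomorphisms may reverse the orientation.

\begin{thmain}\label{t:erg}
Let $G$ be a finitely generated group of $C^{1+\Lip}$ diffeomorphisms of the circle or of a compact interval. If $G$ has a dense orbit, then its action is ergodic. In particular, Conjecture~\ref{conj:erg} is true.
\end{thmain}

The version with a single dense orbit was raised as a further question in \cite[Section 1.1]{DKN09}. Behind Theorem~\ref{t:erg} is a statement that makes no assumption on the dynamics.

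\begin{thmain}\label{t:open}
Let $G$ be a finitely generated group of $C^{1+\Lip}$ circle diffeomorphisms. For every invariant measurable set $A$ and every $\eps>0$ there is an invariant open set $U$ such that $\Leb(A\setminus U)=0$ and $\Leb(U\setminus A)<\eps$.
\end{thmain}

\subsection{Exceptional minimal sets}

An action on the circle that is not minimal and has no finite orbit preserves a unique Cantor set in which every orbit is dense. It is called the \emph{exceptional minimal set}, and the components of its complement are its \emph{gaps}. The companion of Conjecture~\ref{conj:erg} is the following; see \cite[Conjecture 1.2]{A+}.

\begin{conjecture}[Ghys, Sullivan; Hector]\label{conj:exc}
An exceptional minimal set of a finitely generated group of $C^2$ circle diffeomorphisms has zero Lebesgue measure and finitely many orbits of gaps.
\end{conjecture}

The vanishing of the measure was proved in \cite[Theorem D]{DKN09} under the analogue of property~$(\star)$. The whole conjecture was proved for real-analytic groups in \cite{DKN18}. We prove it in general.

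\begin{thmain}\label{t:exc}
Let $\Lambda$ be an exceptional minimal set of a finitely generated group of $C^{1+\Lip}$ circle diffeomorphisms. Then:
\begin{enumerate}
\item $\Leb(\Lambda)=0$.
\item There are only finitely many orbits of gaps of $\Lambda$.
\end{enumerate}
\end{thmain}

\subsection{Conformal measures}

A measure $\nu$ is \emph{$1$-conformal} if $\nu(g(B))=\int_B|g'|\,d\nu$ for all Borel sets $B$ and all $g\in G$. The two theorems above determine the non-atomic measures of this kind on the minimal set.

\begin{thmain}\label{t:conf}
Let $G$ be a finitely generated group of $C^{1+\Lip}$ circle diffeomorphisms, and let $\nu$ be a non-atomic $1$-conformal probability measure. If $G$ has a dense orbit, then $\nu$ is the Lebesgue measure. If $G$ has an exceptional minimal set $\Lambda$, then $\nu(\Lambda)=0$.
\end{thmain}

For the exponent $1$, this removes property~$(\star)$ from \cite[Theorem F]{DKN09}. The case of a single $C^2$ diffeomorphism is covered by the work of Douady and Yoccoz \cite{DY}.

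\subsection{Foliations}

Our argument is local, so it applies to holonomy pseudogroups. Recall that a subset of a foliated manifold is \emph{saturated} if it is a union of leaves. A minimal set is \emph{exceptional} if it is neither a single leaf nor the whole manifold.

\begin{thmain}\label{t:fol}
For a codimension-one $C^2$ foliation of a closed connected manifold, the following hold:
\begin{enumerate}
\item If there is a dense leaf, then every saturated measurable set has zero or full volume.
\item Every exceptional minimal set has zero volume, and its complement has finitely many connected components.
\item The conclusion of Theorem~\ref{t:open} holds, with saturated sets in place of invariant ones.
\end{enumerate}
\end{thmain}

\subsection{Structure of the paper}

Section~\ref{s:background} reviews earlier work, outlines the method, and fixes a setting common to groups and foliations. It also states the variational inequality, which is the only non-elementary result that we use. Section~\ref{s:questions} lists what is left open. Section~\ref{s:distortion} contains the main estimate, Proposition~\ref{p:main}. The theorems are deduced from it in Section~\ref{s:proofs}.

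\section{Background}\label{s:background}

\subsection{Earlier results}\label{ss:earlier}

Katok and Herman proved that a $C^2$ circle diffeomorphism with irrational rotation number is ergodic \cite{KH,He}. For actions without non-expandable points, both conjectures follow from the expansion technique of Shub and Sullivan \cite{SS}; see also \cite{Na04}. Hurder extended this technique to actions with positive Lyapunov expansion exponent (see \cite[Section 1.1]{DKN09}). Cantwell and Conlon treated Markov minimal sets \cite{CC}.

The work that followed \cite{DKN09} aimed at establishing property~$(\star)$. For real-analytic actions this was achieved for virtually free groups \cite{DKN18}, for finitely presented one-ended groups of bounded torsion \cite{FK}, and for groups with infinitely many ends \cite{A+}. The other one-ended groups were left open. In class $C^2$, Czudek recently settled the case of Thompson's group \cite{Cz}. The general $C^2$ problems are listed as open in \cite{Cz} and, for exceptional minimal sets, in \cite{HJX}. The conjectures fail without finite generation and in class $C^1$; examples are discussed in \cite[Section 2.1]{DKN09}.

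\subsection{Outline of the method}

We do not try to expand. We show instead that certain intervals, which we call \emph{light}, can never be expanded. Let $\rho$ be the indicator function of the complement of an invariant set. An interval is light at level $\theta$ if a family of weighted means of $\rho$ over its initial and terminal segments is bounded by $\theta$. The weights are chosen so that projective maps preserve lightness exactly, and so that a union of overlapping light intervals is light.

A smooth generator may raise the level slightly. We follow a light interval along an arbitrary word, merging each image with everything that has been covered before. The rise of the level at one step is then bounded by a product of two factors. The first is the mass of $\rho$ that is covered for the first time. The second measures how far the generator is from being projective at that place and scale. Each factor is summable to a suitable power along the whole word, and H\"older's inequality shows that the level never doubles. Hence the orbit of a light interval lies in an open set on which $\rho$ has small integral.

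Several ingredients are classical. Light intervals are a weighted form of the intervals in F.~Riesz's rising sun lemma. The comparison with projective maps is the principle behind cross-ratio distortion estimates \cite{MS}. The square-summability of the martingale differences of $(\log g')'$ was used for a single diffeomorphism by Katznelson and Ornstein \cite{KO}.

\subsection{Transversals}\label{ss:transversals}

Let $X$ be the circle or the foliated manifold. In the second case, ``orbit'' means leaf and ``invariant'' means saturated. We write $|B|$ for the Lebesgue measure of $B\subset\R$.

We describe the dynamics by a finite union $T\subset\R$ of bounded open intervals, a continuous map $\pi:T\to X$, a finite union $K\subset T$ of compact intervals, and a finite family $\cS$ of maps. Two points of $T$ are \emph{equivalent} if their images lie on the same orbit. For $E\subset X$ we put $E_T=\pi^{-1}(E)$. For $B\subset T$ we let $\Sat(B)$ be the union of the orbits that meet $\pi(B)$. These data have the following properties.

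\begin{itemize}
\item[(T1)] Each $s\in\cS$ is a $C^1$ diffeomorphism between open intervals $D_s$ and $s(D_s)$ of $T$, with $\log|s'|$ Lipschitz. It sends every point to an equivalent one. A compact set $K_s\subset D_s$ is given.
\item[(T2)] Any two equivalent points of $K$ are the ends of a \emph{chain}, that is, of a finite sequence $x_0,x_1,\dots,x_p$ with $x_e=s_e(x_{e-1})$, $s_e\in\cS$ and $x_{e-1}\in K_{s_e}$.
\item[(T3)] One has $\Sat(\Int K)=X$. The operation $\Sat$ takes open sets to open sets and null sets to null sets. For invariant measurable sets $E$, the numbers $\Leb(E)$, $|E_T|$ and $|E_T\cap K|$ are comparable up to fixed factors.
\end{itemize}

For a group acting on $\R/\Z$, take $T=(-4,4)$, $K=K_s=[-1,1]$ and $D_s=(-2,2)$. Let $\cS$ consist of those lifts $s$ of the identity, of the generators and of their inverses for which $s(K)$ meets $K$.

For a foliation, take a finite regular foliated atlas (see \cite[Chapter 1]{CaCo}), and in each chart a compact box, so that the interiors of the boxes still cover $X$. Let $T$ and $K$ be the disjoint unions of the local transversals of the charts and of the boxes. The transitions between plaques of boxes take place on compact subsets of the domains of the transition maps of the atlas. Covering these subsets by finitely many intervals gives $\cS$.

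An action on $[0,1]$ extends to $\R/2\Z$ by $g(-x)=-g(x)$, and this keeps the class $C^{1+\Lip}$. Adding the reflection $x\mapsto -x$ as a generator reduces Theorem~\ref{t:erg} for the interval to the case of the circle.

\subsection{Averages of a bounded function}

Let $n:\R\to\R$ be bounded, measurable and compactly supported. Let $E_in$ be its conditional expectation on the dyadic intervals of length $2^{-i}$, and put $\Delta_in=E_{i+1}n-E_in$. By orthogonality,
\begin{equation}\label{e:haar}
\sum_{i:\,2^{-i}\le\tau}\|\Delta_in\|_2^2\longrightarrow0\qquad\text{as }\tau\to0.
\end{equation}
For $h\ne0$ put $A_hn(x)=\frac1h\int_x^{x+h}n$, and define
\[
\cV^\pm_\tau n(x)=\sup_{0<h_0<\dots<h_l\le\tau}\Big(\sum_{i=1}^l|A_{\pm h_i}n(x)-A_{\pm h_{i-1}}n(x)|^3\Big)^{1/3}.
\]
We use the following case of the variational inequality for averages. It is due to Bourgain \cite{Bo} in $L^2$ and to Jones, Kaufman, Rosenblatt and Wierdl \cite{JKRW} in $L^p$; see also \cite{MTX}.

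\begin{theorem}\label{t:var}
There is an absolute constant $C$ such that $\|\cV^\pm_\infty f\|_3\le C\|f\|_3$ for all $f\in L^3(\R)$.
\end{theorem}

If $f$ is $C^1$ with compact support, then $\cV^\pm_\tau f\le\tau\|f'\|_\infty$, and for $\tau\le1$ this function vanishes outside a fixed bounded set. Such functions are dense in $L^3$ and $\cV_\tau^\pm$ is sublinear. Therefore
\begin{equation}\label{e:var}
\|\cV^\pm_\tau n\|_3\longrightarrow0\qquad\text{as }\tau\to0.
\end{equation}

\section{Open questions}\label{s:questions}

Our proof bypasses property~$(\star)$ and does not establish it. In particular, it does not give the other two conclusions of \cite[Theorem A]{DKN09}, which describe the non-expandable points and their orbits. So the following question from that paper is left open.

\begin{question}
Does every minimal action of a finitely generated group by $C^2$ circle diffeomorphisms, without an invariant probability measure, have property~$(\star)$?
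\end{question}

Katok's theorem only requires the derivative to have bounded variation. Then $(\log g')'$ is merely a measure, and \eqref{e:haar} and \eqref{e:var} are not available.

\begin{question}
Do Theorems~\ref{t:erg} and~\ref{t:exc} hold for $C^1$ diffeomorphisms whose derivatives have bounded variation?
\end{question}

\section{Light intervals and control of distortion}\label{s:distortion}

In this section $T$ and $\cS$ satisfy (T1). The letter $C$ denotes constants that depend only on $T$ and $\cS$. We fix a measurable function $\rho:T\to[0,1]$ that is \emph{admissible}, which means that
\begin{itemize}
\item $\rho\circ s=\rho$ almost everywhere on $D_s$, for every $s\in\cS$;
\item $\int_I\rho>0$ for every nonempty open interval $I\subset T$.
\end{itemize}

\subsection{Light intervals}

For an interval $J=(a,b)\subset T$ put
\[
\phi_J(y)=\Big(\frac{y-a}{b-y}\Big)^9,\qquad\text{so that}\qquad\phi_J'(y)=9|J|\,\frac{(y-a)^8}{(b-y)^{10}}.
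\]
The exponent $9$ is only a convenient large number. For $z\in J$ define
\[
V_J^-(z)=\frac1{\phi_J(z)}\int_a^z\rho\,\phi_J',\qquad V_J^+(z)=\phi_J(z)\int_z^b\rho\,\big|(1/\phi_J)'\big|.
\]
These are weighted means of $\rho$ over $(a,z)$ and $(z,b)$, and they are continuous in $z$. A reflection of the line exchanges them, so we give most arguments for one sign only.

\begin{definition}
For $\theta>0$, the interval $J$ is \emph{$\theta$-light} if $V_J^-\le\theta$ and $V_J^+\le\theta$ on $J$. We denote by $O_\theta$ the union of all $\theta$-light intervals. It is an open set.
\end{definition}

The goal of this section is the following statement. The number $\theta_*$ does not depend on the length of the chain.

\begin{proposition}\label{p:main}
There is $\theta_*>0$ such that, for $0<\theta\le\theta_*$, every chain that starts in $O_\theta$ stays in $O_{2\theta}$.
\end{proposition}

A \emph{marked interval} is a pair $(J,z)$ with $z\in J=(a,b)$. We attach to it
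\[
r=\min(z-a,\,b-z),\qquad\omega(y)=1+\frac{|y-z|}r,\qquad\chi(y)=\frac{(y-a)(b-z)}{(z-a)(b-y)}.
\]
Thus $\chi^9=\phi_J/\phi_J(z)$. For $a<y\le z$ we have
\begin{equation}\label{e:chi}
\chi(y)\le\frac{y-a}{z-a},\qquad\chi(y)\le\frac2{\omega(y)},\qquad\frac{\phi_J'(y)}{\phi_J(z)}\le\frac{18}r\,\chi(y)^8.
\end{equation}
For the second inequality, note that $\chi\le(b-z)/(b-y)=1/\omega$ if $r=b-z$, while $\omega\le2$ on $(a,z]$ if $r=z-a$. The third follows from $\phi_J'(y)\le\chi(y)^8\phi_J'(z)$ and $\phi_J'(z)/\phi_J(z)\le18/r$.

We shall use several times the fact that a non-negative non-decreasing function on an interval is an integral of indicator functions of terminal segments.

\begin{lemma}\label{l:segments}
Let $J=(a,b)\subset T$.
\begin{enumerate}
\item Suppose that $J$ is $\theta$-light. If $a\le y<b$ and $w\ge0$ is bounded and non-decreasing on $(y,b)$, then $\int_y^b(\rho-\theta)w\le0$. Moreover, $\int_P\rho\le\theta|P|$ for every initial or terminal segment $P$ of $J$, including $J$ itself.
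\item Conversely, if $\int_P\rho\le\theta|P|$ for all such segments, then $J$ is $C\theta$-light.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $w_0=|(1/\phi_J)'|$ is positive and decreasing, and $\int_x^b(\rho-\theta)w_0\le0$ for all $x\in J$. Since $w/w_0$ is non-decreasing, the first claim follows for $y>a$, and for $y=a$ by passing to the limit. For the second, take $w=1$ and use the symmetry.

(2) Mark a point $z$. The points of $J$ where $\omega\le2^i$ are within $2^{i+1}r$ of the endpoint closest to $z$, so the integral of $\rho$ over them is at most $2^{i+1}r\theta$. By \eqref{e:chi}, the weight defining $V_J^-(z)$ is at most $Cr^{-1}\omega^{-8}$. Summing over $i\ge0$ gives $V_J^-(z)\le C\theta$.
\end{proof}

\begin{lemma}\label{l:O}
\begin{enumerate}
\item The supremum of the lengths of the $\theta$-light intervals tends to $0$ with $\theta$.
\item One has $\int_{O_\theta}\rho\le2\theta|T|$.
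\item For every $\theta>0$, almost every point of $\{\rho=0\}$ belongs to $O_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $\tau>0$, every interval of $T$ of length at least $\tau$ contains one of finitely many fixed intervals, and $\rho$ has positive integral on each of these. On the other hand, its integral over a $\theta$-light interval is at most $\theta|T|$.

(2) A compact subset of $O_\theta$ is covered by finitely many $\theta$-light intervals, no three of which have a common point. Apply Lemma~\ref{l:segments}(1) to each of them.

(3) Fix $\theta'>0$. Let $F_m$ be the set of $x$ such that $(x-1/m,x+1/m)\subset T$ and $\int_{x-h}^{x+h}\rho\le\theta'h$ for all $0<h\le1/m$. By Lebesgue's differentiation theorem, almost every point of $\{\rho=0\}$ lies in some $F_m$. By Lemma~\ref{l:segments}(2), two points of $F_m$ at distance less than $1/m$ bound a $C\theta'$-light interval. All but countably many points of $F_m$ are accumulated by $F_m$ from both sides, so they lie in $O_{C\theta'}$. Take $\theta'=\theta/C$.
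\end{proof}

\subsection{Unions of light intervals}

When an interval is added to a union of light intervals, only the newly covered points can raise the level.

\begin{lemma}\label{l:merge}
Let $W$ be a finite union of disjoint $\theta$-light intervals. Let $J=(a,b)\subset T$ satisfy
\[
\limsup_{y\to a}V_J^-(y)\le\theta,\qquad\limsup_{y\to b}V_J^+(y)\le\theta.
\]
If $\theta'\ge\theta$ and $V_J^\pm\le\theta'$ on $J\setminus W$, then every component of $W\cup J$ is $\theta'$-light.
\end{lemma}

\begin{proof}
Only the component $H=(\alpha,\alpha')$ that contains $J$ needs to be considered. Its left endpoint is also the left endpoint of an interval $I$ which is either $J$ or a component of $W$. The ratio $\phi_H'/\phi_I'$ has a finite positive limit at $\alpha$. Hence $\limsup_{y\to\alpha}V_H^-(y)\le\theta$.

Suppose that $V_H^-$ takes a value $c>\theta'$, and let $z$ be the first point where it does. Then $\int_\alpha^y(\rho-c)\phi_H'$ is non-positive for $y<z$ and vanishes for $y=z$. Therefore
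\[
\int_y^z(\rho-c)\,\phi_H'\ge0\qquad\text{for all }y\in(\alpha,z).
\]
Let $I=(p,q)\subset H$ be any interval containing $z$. The ratio $\phi_I'/\phi_H'$ is a positive multiple of
\[
\Big(\frac{y-p}{y-\alpha}\Big)^8\Big(\frac{\alpha'-y}{q-y}\Big)^{10},
\]
which is non-decreasing on $I$. It follows that $\int_p^z(\rho-c)\phi_I'\ge0$, that is, $V_I^-(z)\ge c$. If $z\in W$, take for $I$ the component of $W$ containing $z$; otherwise take $I=J$. In both cases we get a contradiction.
\end{proof}

\subsection{The image of a light interval}

For $s\in\cS$ let $t=s^{-1}$ and $u=\log|t'|$. Let $n=u'$ on $s(D_s)$ and $n=0$ elsewhere. This is a bounded function with compact support. We extend $u$ to $\R$ as a primitive of $n$.

Given a marked interval $(J,z)$, let $j$ be the integer with $2^{-j}\le r<2^{1-j}$, and put
\begin{align*}
\eps_s(J,z)&=\inf_{\ell\text{ affine}}\ \sup_{|y-z|\le2|J|}\frac{|u(y)-\ell(y)|}{r+|y-z|},\\
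\beta_s(J,z)&=\sum_{m\ge0}2^{-m/2}\,\big\|\omega^{-1}\Delta_{j+m}n\big\|_2 .
\end{align*}
These numbers measure the oscillation of $n$ near $z$, at scales above and below $r$ respectively. Their definitions are symmetric under $y\mapsto-y$.

\begin{lemma}\label{l:step}
There is $\tau_0>0$ with the following property. Let $I\subset D_s$ be $\theta$-light, and suppose that $J=s(I)=(a,b)$ has length at most $\tau_0$.
\begin{enumerate}
\item For $y\in J$ one has $V_J^-(y)\le e^{C(y-a)}\theta\le2\theta$ and $V_J^+(y)\le e^{C(b-y)}\theta\le2\theta$.
\item Let $W$ be a finite union of disjoint $\theta$-light intervals, let $z\in J\setminus W$, and put $M=\int_{J\setminus W}\rho$. Then
\[
V_J^\pm(z)-\theta\le C\,M^{2/3}(\theta r)^{1/3}\big(\eps_s(J,z)+|J|\big)+C\,(M\theta)^{1/2}\beta_s(J,z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $V_J^-$ and write $\phi=\phi_J$.

\medskip\noindent\emph{Step 1: the distortion of the weight.}
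Put
\[
\widetilde\phi(y)=\Big(\frac{t(y)-t(a)}{t(b)-t(y)}\Big)^9,
\]
and let $k$ be a positive constant multiple of $\widetilde\phi'/\phi'$. According to the orientation of $t$, the function $\widetilde\phi$ is $\phi_I\circ t$ or $(1/\phi_I)\circ t$. Since $I$ is $\theta$-light and $\rho\circ t=\rho$, a change of variables gives
\begin{equation}\label{e:light}
\int_a^y(\rho-\theta)\,k\phi'\le0\qquad\text{for all }y\in J.
\end{equation}
Differentiating $\log k$, we find that almost everywhere on $J$
\begin{equation}\label{e:logk}
(\log k)'=n+4q_a-5q_b,\qquad\text{where}\quad q_c(y)=2\Big(\frac{t'(y)}{t(y)-t(c)}-\frac1{y-c}\Big).
\end{equation}
The coefficients $1,4,-5$ add up to zero, which reflects the projective invariance of lightness.

Let $\bar u$ be the mean of $u$ between $c$ and $y$. As $u$ is Lipschitz,
\[
\frac{t(y)-t(c)}{(y-c)\,t'(y)}=\frac1{y-c}\int_c^ye^{u(x)-u(y)}\,dx=1-(u(y)-\bar u)+O(|y-c|^2).
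\]
Consequently, for $\tau_0$ small,
\begin{equation}\label{e:q}
q_c(y)=\frac{2(u(y)-\bar u)}{y-c}+O(|J|).
\end{equation}
In particular $|(\log k)'|\le C$. Together with \eqref{e:light} this gives $V_J^-(y)\le e^{C(y-a)}\theta$, and assertion (1) follows.

From now on we normalize $k(z)=1$. Since $(\log\phi')'\ge8/|J|$, we may choose $\tau_0$ so small that
\[
\tfrac12\le k\le2,\qquad\int_J|(1/k)'|\le\tfrac12,\qquad k\phi'\text{ is increasing on }J.
\]

\medskip\noindent\emph{Step 2: the newly covered mass.}
Let $\delta=V_J^-(z)-\theta$. We may assume that $\delta>0$. For $a\le y\le z$ put
\[
\Psi(y)=\frac1{\phi(z)}\int_a^y(\theta-\rho)\,k\phi'.
\]
By \eqref{e:light} we have $\Psi\ge0$. Integration by parts gives
\begin{equation}\label{e:parts}
\delta=-\int_a^z\frac{\Psi'}k=-\Psi(z)+\int_a^z\Psi\,(1/k)'.
\end{equation}
As $\delta>0$, this shows that $\Psi(z)\le\frac12\sup\Psi$.

We now use the hypothesis $z\notin W$. It implies that each component of $W$ that meets $(y,z)$ meets it in a terminal segment of that component. By Lemma~\ref{l:segments}(1), the integral of $(\rho-\theta)k\phi'$ over such a segment is non-positive. Hence
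\[
\Psi(y)-\Psi(z)=\frac1{\phi(z)}\int_y^z(\rho-\theta)\,k\phi'\le\frac1{\phi(z)}\int_{(y,z)\setminus W}\rho\,k\phi'\le\frac{18M}r.
\]
It follows that $\sup\Psi\le36M/r$. From \eqref{e:light} we also get
\[
\int_a^y|\Psi'|\le\frac{2\theta}{\phi(z)}\int_a^yk\phi'\le4\theta\,\chi(y)^9.
\]

Let $\psi=\Psi/k$ on $(a,z)$ and $\psi=0$ elsewhere. For $a<y\le z$, the total variation of $\psi$ on $(-\infty,y]$ is at most $C\theta\chi(y)^9$, including the jump at $z$ when $y=z$. So $\psi$ is bounded both by $CM/r$ and by $C\theta\chi^9$. Taking a weighted geometric mean, and using $\chi\le2/\omega$ for the last inequality, we obtain
\begin{equation}\label{e:psi}
0\le\psi\le\frac{CM}r,\qquad\psi\le C\Big(\frac Mr\Big)^{2/3}\theta^{1/3}\chi^3\ \text{ on }(a,z),\qquad\int\omega^2\,|d\psi|\le C\theta.
\end{equation}
Moreover, \eqref{e:parts} gives
\begin{equation}\label{e:delta}
\delta\le-\int\psi\,(\log k)'.
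\end{equation}

\medskip\noindent\emph{Step 3: scales above $r$.}
Let $\eps>\eps_s(J,z)$. Choose an affine function $\ell$, of slope $\gamma$, such that $|u-\ell|\le\eps r\omega$ within distance $2|J|$ of $z$. By \eqref{e:logk},
\[
(\log k)'=(n-E_jn)+R,\qquad R=(E_jn-\gamma)+4(q_a-\gamma)-5(q_b-\gamma).
\]
Fix $y\in(a,z)$. The value $E_jn(y)-\gamma$ is a difference quotient of $u-\ell$ over an interval that contains $y$ and has length between $r/2$ and $r$. So it is at most $C\eps\omega(y)$ in absolute value.

The main term in \eqref{e:q} equals $\gamma$ when $u$ is replaced by $\ell$. Also, $|u-\ell|\le2\eps(z-a)$ on $[a,y]$ and $|u-\ell|\le2\eps(b-y)$ on $[y,b]$. Hence
\[
|q_a(y)-\gamma|\le8\eps\,\frac{z-a}{y-a}+C|J|,\qquad|q_b(y)-\gamma|\le8\eps+C|J|.
\]
By \eqref{e:chi}, these bounds give $|R|\le C(\eps+|J|)/\chi$ on $(a,z)$, and $\int_a^z\chi^2\le Cr$. The second bound in \eqref{e:psi} now yields
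\begin{equation}\label{e:coarse}
\Big|\int\psi R\Big|\le C\,M^{2/3}(\theta r)^{1/3}(\eps+|J|).
\end{equation}

\medskip\noindent\emph{Step 4: scales below $r$.}
We have $n-E_jn=\sum_{m\ge0}\Delta_{j+m}n$ in $L^2$. Fix $m$, and let $Q$ run over the dyadic intervals of length $2^{-j-m}\le2^{-m}r$. On each $Q$, the function $\Delta_{j+m}n$ has zero mean and $\omega$ varies by a factor of at most $2$. By the first and third bounds in \eqref{e:psi},
\[
\sum_Q(\osc_Q\psi)^2\sup_Q\omega^2\le C\,\sup\psi\int\omega^2\,|d\psi|\le\frac{CM\theta}r.
\]
The Cauchy--Schwarz inequality then gives
\[
\Big|\int\psi\,\Delta_{j+m}n\Big|\le\sum_Q\osc_Q\psi\int_Q|\Delta_{j+m}n|\le C\,2^{-m/2}(M\theta)^{1/2}\big\|\omega^{-1}\Delta_{j+m}n\big\|_2.
\]
Summing over $m$, we get $|\int\psi\,(n-E_jn)|\le C(M\theta)^{1/2}\beta_s(J,z)$. Together with \eqref{e:delta} and \eqref{e:coarse}, and letting $\eps$ decrease to $\eps_s(J,z)$, this proves assertion (2).
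\end{proof}

\subsection{Summing the errors}

The next lemma does not involve $\rho$. The intervals in it may overlap with arbitrarily high multiplicity. All that matters is that each marked point is new.

\begin{lemma}\label{l:sum}
There is a function $\eta$, with $\eta(\tau)\to0$ as $\tau\to0$, with the following property. Let $(J_e,z_e)$ be a finite sequence of marked intervals of length at most $\tau$ such that
\begin{equation}\label{e:new}
z_{e'}\notin J_e\qquad\text{whenever }e<e'.
\end{equation}
Then, for every $s\in\cS$,
\[
\sum_e\beta_s(J_e,z_e)^2\le\eta(\tau),\qquad\sum_er_e\big(\eps_s(J_e,z_e)+|J_e|\big)^3\le\eta(\tau).
\]
\end{lemma}

\begin{proof}
\emph{The first sum.} By \eqref{e:new}, the points $z_e$ with a given value $j_e=j$ are $2^{-j}$-separated. Hence $\sum_{e:\,j_e=j}\omega_e^{-2}\le C$ everywhere. For every $m\ge0$ it follows that
\[
\sum_e\big\|\omega_e^{-1}\Delta_{j_e+m}n\big\|_2^2\le C\sum_{i:\,2^{-i}\le\tau}\|\Delta_in\|_2^2.
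\]
We conclude by Minkowski's inequality and \eqref{e:haar}.

\medskip\noindent\emph{The second sum.} By symmetry, it suffices to treat the indices for which $z_e$ lies in the right half of $J_e=(a_e,b_e)$. Then $P_e=(z_e,b_e)$ has length $r_e$. Put $H_e=[r_e/6,\,3|J_e|]$ and
\[
o_e(x)=\osc_{h\in H_e}A_hn(x)+\osc_{h\in H_e}A_{-h}n(x).
\]

We first claim that
\begin{equation}\label{e:osc}
r_e\,\eps_s(J_e,z_e)^3\le3\int_{P_e}o_e^3.
\end{equation}
Choose $x_1$ in the left third and $x_2$ in the right third of $P_e$, at both of which $o_e^3\le3r_e^{-1}\int_{P_e}o_e^3$. Let $\ell$ be the affine function that agrees with $u$ at $x_1$ and $x_2$. Its slope is
\[
\gamma=A_hn(x_1)=A_{-h}n(x_2),\qquad\text{where }h=x_2-x_1\in H_e.
\]
Let $|y-z_e|\le2|J_e|$. If $y\ge(x_1+x_2)/2$, then $y-x_1\in H_e$, and
\[
|u(y)-\ell(y)|=|A_{y-x_1}n(x_1)-\gamma|\,(y-x_1)\le o_e(x_1)\,(r_e+|y-z_e|).
\]
Otherwise the same argument applies at $x_2$, with the backward averages. This proves \eqref{e:osc}.

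Next, fix $x$, and let $e_1<e_2<\cdots$ be the indices with $x\in P_e$. Put $d_e=x-a_e$, so that $d_e>|J_e|/2$. If $e<e'$ are two of these indices, then $z_{e'}<x<b_e$, and \eqref{e:new} forces $z_{e'}\le a_e$. Therefore
\[
r_{e'}>d_e,\qquad d_{e'}=(x-z_{e'})+(z_{e'}-a_{e'})\ge d_e+r_{e'}>2d_e.
\]
Hence $r_{e_{i+7}}>2^6d_{e_i}>32|J_{e_i}|$, so the range $H_{e_{i+7}}$ lies strictly to the right of $H_{e_i}$. Splitting the indices $i$ into residue classes modulo $7$, we get
\[
\sum_{e:\,x\in P_e}o_e(x)^3\le C\big(\cV^+_{3\tau}n(x)^3+\cV^-_{3\tau}n(x)^3\big),\qquad\sum_{e:\,x\in P_e}|J_e|^3\le C\tau^3.
\]
Integrating over $x\in T$ and using \eqref{e:osc}, we see that the second sum is at most
\[
C\big(\|\cV^+_{3\tau}n\|_3^3+\|\cV^-_{3\tau}n\|_3^3+\tau^3\big).
\]
This tends to zero by \eqref{e:var}. Since $\cS$ is finite, one function $\eta$ serves for all $s$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}

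Let $\tau=\tau(\theta)$ be the supremum of the lengths $|s(I)|$, over all $s\in\cS$ and all $2\theta$-light intervals $I\subset D_s$. By Lemma~\ref{l:O}(1), $\tau\to0$ as $\theta\to0$. We take $\theta$ so small that $\tau\le\tau_0$ and that, for each $s$, every $2\theta$-light interval meeting $K_s$ is contained in $D_s$.

Consider a chain $x_e=s_e(x_{e-1})$ with $x_0\in O_\theta$. We construct numbers $\theta=\theta_0\le\theta_1\le\cdots$ and open sets $W_0\subset W_1\subset\cdots$ such that $x_e\in W_e$ and $W_e$ is a finite union of disjoint $\theta_e$-light intervals. Let $W_0$ be a $\theta$-light interval containing $x_0$. As long as $\theta_{e-1}\le2\theta$, let $I_e$ be the component of $W_{e-1}$ containing $x_{e-1}$, and put
\[
J_e=s_e(I_e),\qquad W_e=W_{e-1}\cup J_e.
\]
Let $\theta_e$ be the least number, not smaller than $\theta_{e-1}$, that bounds $V_{J_e}^-$ and $V_{J_e}^+$ on $J_e\setminus W_{e-1}$. By Lemma~\ref{l:step}(1) we have $\theta_e\le2\theta_{e-1}$. By the same assertion and Lemma~\ref{l:merge}, the components of $W_e$ are $\theta_e$-light.

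It suffices to show that $\theta_e$ never exceeds $2\theta$. Suppose that it does so for the first time at step $p$. Then $\theta_p\le4\theta$. The sets $J_e\setminus W_{e-1}$ are pairwise disjoint, so the masses $M_e=\int_{J_e\setminus W_{e-1}}\rho$ satisfy
\begin{equation}\label{e:mass}
\sum_{e\le p}M_e\le\int_{W_p}\rho\le4\theta|T|.
\end{equation}
For each $e\le p$ with $\theta_e>\theta_{e-1}$, choose a point $z_e\in J_e\setminus W_{e-1}$ and a sign such that
\[
\theta_e-\theta_{e-1}\le2\big(V^\pm_{J_e}(z_e)-\theta_{e-1}\big).
\]
These marked intervals have length at most $\tau$ and satisfy \eqref{e:new}. Write $\eps_e=\eps_{s_e}(J_e,z_e)$ and $\beta_e=\beta_{s_e}(J_e,z_e)$. We sum the estimate of Lemma~\ref{l:step}(2) over these indices and apply H\"older's inequality:
\begin{align*}
\theta<\theta_p-\theta_0&\le C\theta^{1/3}\Big(\sum M_e\Big)^{2/3}\Big(\sum r_e(\eps_e+|J_e|)^3\Big)^{1/3}+C\theta^{1/2}\Big(\sum M_e\Big)^{1/2}\Big(\sum\beta_e^2\Big)^{1/2}\\
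&\le C\theta\,\big(\eta(\tau)^{1/3}+\eta(\tau)^{1/2}\big).
\end{align*}
The last line uses \eqref{e:mass} and Lemma~\ref{l:sum}, applied to each of the finitely many $s\in\cS$. Since $\eta(\tau(\theta))\to0$, this is impossible once $\theta$ is smaller than a threshold that does not depend on the chain. \qed

\medskip

We shall often use the proposition in the following form.

\begin{corollary}\label{c:obstacle}
Assume {\rm(T1)} and {\rm(T2)}. Let $x_0\in K$, and suppose that $\rho\ge c>0$ on some interval having $x_0$ as an endpoint. Then, for $\theta$ small enough, no point of $O_\theta\cap K$ is equivalent to $x_0$.
\end{corollary}

\begin{proof}
Otherwise (T2) and Proposition~\ref{p:main} put $x_0$ in a $2\theta$-light interval. For small $\theta$ this interval is short, so it has an initial or terminal segment on which $\rho\ge c$. By Lemma~\ref{l:segments}(1), this gives $c\le2\theta$, which fails for small $\theta$.
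\end{proof}

\section{Proofs}\label{s:proofs}

We use the notation of Section~\ref{ss:transversals}. The proofs of Theorems~\ref{t:erg}, \ref{t:open} and~\ref{t:exc} apply to groups and to foliations alike, so they also prove Theorem~\ref{t:fol}.

\subsection{Ergodicity}

\begin{proof}[Proof of Theorem~\ref{t:open}]
Let $U_0$ be the union of all invariant open sets in which $A$ has full measure. Then $U_0\setminus A$ is null. Put $B=A\setminus U_0$, and let $\rho$ be the indicator function of $T\setminus B_T$.

This function is admissible. Indeed, suppose that $B_T$ has full measure in an open interval $I$. By (T3), $A$ has full measure in the invariant open set $\Sat(I)$. So $\Sat(I)\subset U_0$, which is absurd because $B$ misses $U_0$.

For $\theta\le\theta_*$, consider the invariant open set $U_1=\Sat(O_\theta\cap\Int K)$. By Lemma~\ref{l:O}(3) and (T3), the set $B\setminus U_1$ is null. By (T2) and Proposition~\ref{p:main}, we have $(U_1)_T\cap K\subset O_{2\theta}$. Lemma~\ref{l:O}(2) then gives
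\[
|(U_1\setminus B)_T\cap K|\le\int_{O_{2\theta}}\rho\le4\theta|T|.
\]
By (T3), the set $U=U_0\cup U_1$ has the required properties when $\theta$ is small.
\end{proof}

\begin{proposition}\label{p:null}
Let $F\subset X$ be closed, invariant and nowhere dense. Let $x_0\in K$ be an endpoint of an open interval of $T$ that is disjoint from $F_T$, and let $Y$ be the closure of the orbit of $\pi(x_0)$. Then $\Leb(F\cap Y)=0$.
\end{proposition}

\begin{proof}
By (T3), the closed set $F_T$ is nowhere dense. So the indicator function $\rho$ of $T\setminus F_T$ is admissible. Suppose that $F\cap Y$ has positive measure. By (T3) and Lemma~\ref{l:O}(3), the set $O_\theta\cap\Int K$ meets $Y_T$ for every $\theta>0$. Its saturation is open and meets $Y$, so it contains $\pi(x_0)$. This contradicts Corollary~\ref{c:obstacle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:erg}]
Choose $x_0\in K$ such that $\pi(x_0)$ has a dense orbit. For a nonempty open set $B\subset X$, let $F_B$ be the union of the orbits that miss $B$. This set is closed and invariant. It misses the dense orbit, so it is nowhere dense and $x_0\notin(F_B)_T$. By Proposition~\ref{p:null} it is null. Letting $B$ run over a countable basis, we see that almost every point has a dense orbit. Thus every nonempty invariant open set has full measure.

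Now let $A$ be invariant and of positive measure. The sets $U$ given by Theorem~\ref{t:open} are nonempty, and hence of full measure. Therefore $\Leb(X\setminus A)<\eps$ for every $\eps>0$.
\end{proof}

\subsection{Exceptional minimal sets}

An exceptional minimal set $\Lambda$ is nowhere dense. Hence $\Lambda_T$ is closed and nowhere dense, and it meets $\Int K$. We can therefore fix a point $x_0\in\Lambda_T\cap\Int K$ that is an endpoint of a component of $T\setminus\Lambda_T$. The orbit of $\pi(x_0)$ is dense in $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{t:exc}(1)]
Apply Proposition~\ref{p:null} with $F=Y=\Lambda$.
\end{proof}

For the second assertion we use a conformal measure as a new coordinate. This change of coordinate need not preserve the class $C^2$, but it preserves the class $C^{1+\Lip}$.

\begin{lemma}\label{l:conj}
Let $\nu$ be a finite non-atomic measure on $T$ that is $1$-conformal for the maps $s\in\cS$. Let $h$ be a homeomorphism from $T$ onto a finite union of bounded open intervals, increasing on each component, that carries $\Leb+\nu$ to the Lebesgue measure. Then the maps $\widetilde s=hsh^{-1}$ satisfy {\rm(T1)} and {\rm(T2)}, with the compact sets $h(K_s)$ and $h(K)$.
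\end{lemma}

\begin{proof}
The measure $\lambda=\Leb+\nu$ is $1$-conformal. For $x<y$ in $D_s$ this gives
\[
\widetilde s(h(y))-\widetilde s(h(x))=\int_x^ys'\,d\lambda=\int_{h(x)}^{h(y)}s'\circ h^{-1}.
\]
So $\widetilde s$ is $C^1$, with derivative $s'\circ h^{-1}$. Since $h^{-1}$ is $1$-Lipschitz on each component, $\log|\widetilde s'|$ is Lipschitz. The other requirements are purely topological.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exc}(2)]
Suppose that $X\setminus\Lambda$ splits into infinitely many disjoint nonempty invariant open sets $U_1,U_2,\dots$ These are the orbits of the gaps in the case of a group, and the components of $X\setminus\Lambda$ in the case of a foliation. Let $\nu_i$ be the restriction of the Lebesgue measure to $(U_i)_T$, normalized by $\nu_i(K)=1$. By (T3), the total masses $\nu_i(T)$ are bounded.

Along a subsequence, the restrictions $\nu_i|_K$ converge weakly to a probability measure $\nu_\infty$. Each component of $T\setminus\Lambda_T$ is charged by only one $\nu_i$. So $\nu_\infty$ is carried by $\Lambda_T$, and it is singular by the first part of the theorem. Thus, for each $m\ge1$, there is an open interval $I_m\subset T$ with $\nu_\infty(I_m)>8^m|I_m|$, so short that $I_m\cap K$ is connected. We can then choose two distinct indices $i=i_m,i_m'$ for which
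\[
\nu_i(I_m\cap K)>8^m|I_m|.
\]

Fix one of these two indices. Consider the union of the open intervals $P\subset I_m$ with $\nu_i(P)<4^m|P|$. By the covering argument of Lemma~\ref{l:O}(2), its $\nu_i$-measure is at most $2\cdot4^m|I_m|\le8^m|I_m|$. Hence some point of $(U_i)_T\cap I_m\cap K$ lies outside this union. Since $\nu_i$ has no atoms, every interval $P\subset I_m$ having that point as an endpoint satisfies $\nu_i(P)\ge4^m|P|$.

The two points obtained for $i_m$ and $i_m'$ bound an open interval $J_m\subset K$. They lie in different components of $T\setminus\Lambda_T$, so $J_m$ meets $\Lambda_T$. By minimality and (T3), $J_m$ contains a point equivalent to $x_0$.

Now put
\[
\nu=\sum_{m\ge1}2^{-m}(\nu_{i_m}+\nu_{i_m'}).
\]
This is a finite measure with a density $f$ that is constant on each $(U_i)_T$ and zero on $\Lambda_T$. In particular it is $1$-conformal. Every initial or terminal segment $P$ of $J_m$ satisfies $\nu(P)\ge2^m|P|$.

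Let $h$ be as in Lemma~\ref{l:conj}, and put $\rho=1/(1+f\circ h^{-1})$. This function is admissible for the conjugated system. For the segments $P$ above,
\[
\int_{h(P)}\rho=|P|\le2^{-m}|h(P)|.
\]
By Lemma~\ref{l:segments}(2), the interval $h(J_m)$ is $C2^{-m}$-light. On the other hand, $\rho$ is a positive constant on an interval with endpoint $h(x_0)$. The conjugated system and the function $\rho$ do not depend on $m$. For large $m$ this contradicts Corollary~\ref{c:obstacle}.
\end{proof}

\subsection{Conformal measures}

\begin{proof}[Proof of Theorem~\ref{t:conf}]
Let $h$ be a homeomorphism onto a circle of length $2$ that carries $\lambda=\Leb+\nu$ to the Lebesgue measure. By the computation in Lemma~\ref{l:conj}, the group $hGh^{-1}$ consists of $C^{1+\Lip}$ diffeomorphisms.

If $G$ has a dense orbit, Theorem~\ref{t:erg} applied to $hGh^{-1}$ shows that $G$ is ergodic with respect to $\lambda$. The density $d\nu/d\lambda$ is invariant, because both measures are $1$-conformal. So it is constant, and $\nu=\Leb$. If $G$ has an exceptional minimal set $\Lambda$, Theorem~\ref{t:exc} applied to $hGh^{-1}$ gives $\lambda(\Lambda)=0$.
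\end{proof}

\begin{thebibliography}{99}

\bibitem{A+} S.~Alvarez, D.~Filimonov, V.~Kleptsyn, D.~Malicet, C.~Meni\~no Cot\'on, A.~Navas, M.~Triestino. Groups with infinitely many ends acting analytically on the circle. \emph{J. Topol.} 12 (2019); arXiv:1506.03839.

\bibitem{Bo} J.~Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} 69 (1989), 5--45.

\bibitem{CaCo} A.~Candel, L.~Conlon. \emph{Foliations I}. Amer. Math. Soc., 2000.

\bibitem{CC} J.~Cantwell, L.~Conlon. Foliations and subshifts. \emph{Tohoku Math. J.} 40 (1988), 165--187.

\bibitem{Cz} K.~Czudek. Ergodicity of $C^2$ minimal actions of Thompson group $T$ on the circle. arXiv:2605.21761 (2026).

\bibitem{DKN09} B.~Deroin, V.~Kleptsyn, A.~Navas. On the question of ergodicity for minimal group actions on the circle. \emph{Mosc. Math. J.} 9 (2009), 263--303.

\bibitem{DKN18} B.~Deroin, V.~Kleptsyn, A.~Navas. On the ergodic theory of free group actions by real-analytic circle diffeomorphisms. \emph{Invent. Math.} 212 (2018), 731--779.

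\bibitem{DY} R.~Douady, J.-C.~Yoccoz. Nombre de rotation des diff\'eomorphismes du cercle et mesures automorphes. \emph{Regul. Chaotic Dyn.} 4 (1999).

\bibitem{FK} D.~Filimonov, V.~Kleptsyn. One-end finitely presented groups acting on the circle. \emph{Nonlinearity} 27 (2014), 1205--1223.

\bibitem{HJX} W.~He, Y.~Jiao, D.~Xu. Dimension theory of group actions by circle diffeomorphisms II: Minimal sets. arXiv:2304.08372.

\bibitem{He} M.~Herman. Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations. \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.

\bibitem{JKRW} R.~Jones, R.~Kaufman, J.~Rosenblatt, M.~Wierdl. Oscillation in ergodic theory. \emph{Ergodic Theory Dynam. Systems} 18 (1998), 889--935.

\bibitem{KH} A.~Katok, B.~Hasselblatt. \emph{Introduction to the Modern Theory of Dynamical Systems}. Cambridge Univ. Press, 1995.

\bibitem{KO} Y.~Katznelson, D.~Ornstein. The absolute continuity of the conjugation of certain diffeomorphisms of the circle. \emph{Ergodic Theory Dynam. Systems} 9 (1989), 681--690.

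\bibitem{MTX} T.~Ma, J.~L.~Torrea, Q.~Xu. Weighted variation inequalities for differential operators and singular integrals. \emph{J. Funct. Anal.} 268 (2015); arXiv:1301.6859.

\bibitem{MS} W.~de Melo, S.~van Strien. \emph{One-Dimensional Dynamics}. Springer, 1993.

\bibitem{Na04} A.~Navas. Sur les groupes de diff\'eomorphismes du cercle engendr\'es par des \'el\'ements proches des rotations. \emph{Enseign. Math.} 50 (2004), 29--68.

\bibitem{Na18} A.~Navas. Group actions on 1-manifolds: a list of very concrete open questions. \emph{Proc. ICM 2018}; arXiv:1712.06462.

\bibitem{SS} M.~Shub, D.~Sullivan. Expanding endomorphisms of the circle revisited. \emph{Ergodic Theory Dynam. Systems} 5 (1985), 285--289.

\end{thebibliography}

\end{document}
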